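# Counting $G_2$–instantons over Joyce–Karigiannis manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine entire moduli spaces of $G_2$–instantons over compact manifolds with holonomy equal to $G_2$. The manifolds are the Joyce–Karigiannis resolutions of $(S^1\times X)/\mathbf Z_2$, where $X$ is a real Calabi–Yau $3$–fold. Under a purely algebro-geometric minimality condition we prove that every $G_2$–instanton comes from a stable bundle over $X$. The moduli space is then compact, and its count is a real Donaldson–Thomas number of $X$. As an application, we exhibit characteristic classes which are carried by exactly one, and by exactly thirty-two, non-flat $G_2$–instantons.

## 1 Introduction

Let $Y$ be a compact $7$–manifold with a torsion-free $G_2$–structure $\phi$, and set $\psi:=*\phi$. A **$G_2$–instanton** is a connection $A$ with $F_A\wedge\psi=0$. This equation has index zero, and Donaldson and Thomas [DT98] proposed to count its solutions in the spirit of the Casson invariant; see also [DS11].

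For holonomy equal to $G_2$, solutions have been obtained by gluing over generalised Kummer constructions [Wal13, Gut25], twisted connected sums [SEW15, Wal16, MNS21] and resolutions of orbifolds [Pla22]. Gluing produces some points of a moduli space. In order to count, one has to know that there are no others. This requires control of arbitrary solutions, which might bubble or become singular. Such control is available for flat bundles [Ma23] and for product manifolds [Lew98, Wan20]. In this article we obtain it for non-flat bundles over a class of manifolds with full holonomy.

**Definition 1.1.** A **real Calabi–Yau $3$–fold** is a compact simply-connected Calabi–Yau $3$–fold $(X,\omega,\Omega)$ with an anti-holomorphic involution $\sigma$ such that $\sigma^*\omega=-\omega$ and $\sigma^*\Omega=\bar\Omega$. It is **resolvable** if the fixed locus $X^\sigma$ is non-empty and carries a nowhere vanishing harmonic $1$–form.

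Let $\beta$ be the coordinate on $S^1=\mathbf R/2\mathbf Z$. The involution $(\beta,x)\mapsto(-\beta,\sigma x)$ preserves $\phi_0:=d\beta\wedge\omega+\operatorname{Re}\Omega$. Hence $Y_0:=(S^1\times X)/\mathbf Z_2$ is a $G_2$–orbifold. If $X$ is resolvable, then Joyce and Karigiannis [JK21] construct a simply-connected resolution $\pi\colon Y\to Y_0$. It carries torsion-free $G_2$–structures $\phi_t$, $0<t\ll1$, with holonomy $G_2$. We identify $X$ with the slice $\{\beta=\frac12\}\subset Y$.

The discriminant of a sheaf of rank $n$ is $\Delta(\mathscr F):=2nc_2-(n-1)c_1^2$. That of a $\mathrm{PU}(n)$–bundle is $\Delta(E):=c_2(\mathfrak g_E\otimes\mathbf C)$. Fix $n\geq2$, a class $\ell\in H^2(X;\mathbf Z)$ and a $\sigma$–invariant class $\Delta\in H^4(X;\mathbf R)\subset H^4(S^1\times X;\mathbf R)$. Denote by $\mathscr M_t$ the moduli space of **all** $G_2$–instantons over $(Y,\phi_t)$ on all $\mathrm{PU}(n)$–bundles $E$ with
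$$w_2(E|_X)=\ell \bmod n\quad\text{and}\quad \Delta(E)=\pi^*\Delta\in H^4(Y;\mathbf R).$$

**Definition 1.2.** The triple $(n,\ell,\Delta)$ is **minimal** if the following holds. Every slope-polystable reflexive sheaf $\mathscr F$ over $X$ of rank $n$ with $c_1(\mathscr F)=\ell$ and $\Delta(\mathscr F)\cdot\omega\leq\Delta\cdot\omega$ is locally free and stable, and has $\Delta(\mathscr F)\cdot\omega=\Delta\cdot\omega$.

By [UY86], a stable bundle $\mathscr E$ determines a Hermitian–Yang–Mills (HYM) connection on the associated $\mathrm{PU}(n)$–bundle. Its stabiliser is trivial, because $X$ is simply-connected.

**Definition 1.3.** $\mathscr E$ is **definite** if $\sigma$ has a lift to the $\mathrm{PU}(n)$–bundle which preserves this connection and is the identity over $X^\sigma$. We denote by $\mathscr N$ the moduli space of definite stable bundles of rank $n$ with $c_1=\ell$ and discriminant $\Delta$.

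Thus $\mathscr N$ is a union of components of the real locus of the moduli space of stable bundles. For $n=2$ it consists of the quaternionic bundles.

In the minimal case $\mathscr N$ is compact. It is then the zero set of a section $s$ of a vector bundle $O$ over a compact manifold with boundary $\mathscr K$, with $\operatorname{rk}O=\dim\mathscr K$; see Definition 5.1. We call the relative Euler number $e(O,s)\in\mathbf Z_2$ the **real Donaldson–Thomas number**. Our main result is the following.

**Theorem 1.4.** *Let $X$ be a resolvable real Calabi–Yau $3$–fold and let $(n,\ell,\Delta)$ be minimal. For all sufficiently small $t$ there are a section $s_t$ of $O$, with $s_t\to s$ in $C^1$, and a homeomorphism*
$$s_t^{-1}(0)\cong\mathscr M_t .$$
*Every instanton in $\mathscr M_t$ is irreducible, and its space of infinitesimal deformations is isomorphic to the kernel of $ds_t$ at the corresponding zero. In particular, $\mathscr M_t$ is compact and the following hold:*

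1. *If $e(O,s)\neq0$, then $\mathscr M_t\neq\emptyset$. If all instantons in $\mathscr M_t$ are unobstructed, then $\#\mathscr M_t\equiv e(O,s)\bmod 2$.*
2. *If the moduli scheme of stable bundles is smooth along $\mathscr N$, then $\mathscr M_t$ is the zero set of a vector field on $\mathscr N$. Hence the count is $\chi(\mathscr N)$ modulo two.*
3. *If $H^1(X,\mathscr End_0\,\mathscr E)=0$ for all $\mathscr E\in\mathscr N$, then $\mathscr M_t$ is in bijection with $\mathscr N$ and consists of unobstructed instantons.*

**Theorem 1.5.** *Let $k\in\{0,2\}$. There are a resolvable real Calabi–Yau $3$–fold $X\subset\mathbf P^1\times\mathbf P^4$, cut out by equations of bidegrees $(k,2)$ and $(2-k,3)$, and a minimal triple $(2,\ell,\Delta)$ with the following property. For all sufficiently small $t$,*
$$\#\mathscr M_t=1\ \text{ if }k=0\qquad\text{and}\qquad\#\mathscr M_t=32\ \text{ if }k=2.$$
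*All of these $\mathrm{SO}(3)$–instantons are non-flat, irreducible and unobstructed.*

*Remark 1.6.* Sá Earp and Walpuski [SEW15] glue transverse pairs of holomorphic bundles over building blocks. They suggest, in analogy with the Atiyah–Floer conjecture, that $G_2$–instantons are governed by such algebraic data. Theorem 1.4 proves a statement of this kind, in both directions and without transversality, for a different degeneration. We do not treat general twisted connected sums. Nor do we determine signs, or claim that the count survives large deformations of $\phi_t$.

*Remark 1.7.* The closest gluing theorem is Platt's [Pla22], which also allows non-trivial isotropy along the singular set. The main new point here is the converse. A basic difficulty is that instantons might bubble along cycles inside the exceptional set. These have volume $O(t^2)$ and are invisible in the limit $t\to0$. Theorem 3.1 excludes this.

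Step 1 in Section 4 adapts the Chern–Weil argument of Lewis [Lew98] and Wang [Wan20]. Section 6 uses the methods of Mukai [Muk87], Langton [Lan75] and Thomas [Tho00] for bundles over $K3$ surfaces and $K3$ fibrations. Resolvability in Theorem 1.5 comes from the work of Chiu, Platt and Spicer [CPS26].

**Outline.** Section 2 collects what we need about $(Y,\phi_t)$. Section 3 proves an $\varepsilon$–regularity theorem along the exceptional set. Section 4 shows that every sequence of instantons converges to a point of $\mathscr N$. Section 5 proves Theorem 1.4, and Section 6 proves Theorem 1.5.

**Conventions.** The constants $C$ are independent of $t$, and $o(1)$ refers to $t\to0$. We write $\|\cdot\|_p$ for the $L^p$ norm over $(Y,g_t)$.

## 2 The Joyce–Karigiannis construction

### 2.1 The resolution

The singular set of $Y_0$ is $S:=\{0,1\}\times X^\sigma$. Let $\lambda$ be the given harmonic $1$–form on $S$. The cross product with $\lambda/|\lambda|$ is a complex structure $I$ on the normal bundle $\nu$. A neighbourhood of $S$ is a disc bundle in $\nu/\pm1$, and $Y$ is obtained by blowing up the origin in each fibre $\mathbf C^2/\pm1$.

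Set $Q:=\pi^{-1}(S)$. Denote by $r$ the radius function of $\nu$, extended to a function on $Y$ which is positive off $Q$. Set
$$U_\rho:=\{r\leq\rho\}\quad\text{and}\quad\varrho:=r+t.$$
Let $U:=U_{\rho_1}$ for some small $\rho_1$, and denote by $p\colon U\to S$ the projection.

Each fibre of $p$ carries an Eguchi–Hanson hyperkähler structure $(\omega_1,\omega_2,\omega_3)$. Here $\omega_2+i\omega_3=dz_1\wedge dz_2$ and $\omega_1=-\frac14 dI\,df_a$, where
$$f_a=\sqrt{r^4+a^2}+2a\log r-a\log\big(\sqrt{r^4+a^2}+a\big)\quad\text{and}\quad a=t^2|\lambda|.$$
Choose a unitary connection on $\nu$, and a local orthonormal coframe of $S$ with $e^1=\lambda/|\lambda|$ adapted to the $\omega_i$. This defines the model $G_2$–structure $\phi_t^\flat:=p^*\mathrm{vol}_S-\sum e^i\wedge\omega_i$ on $U$.

**Theorem 2.1** ([JK21, Theorem 6.4 and its proof]). *For small $t$ there is a torsion-free $G_2$–structure $\phi_t$ on $Y$ with holonomy $G_2$ such that*
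$$|\phi_t-\phi_t^\flat|\leq C\varrho+o(1)\ \text{ on }U\qquad\text{and}\qquad\phi_t\to\phi_0\ \text{ in }C^\infty_{\rm loc}(Y\setminus Q).\tag{2.2}$$

Joyce and Karigiannis write down closed $G_2$–structures satisfying (2.2) and perturb them by $O(t^{1/18})$ in $C^0$. They record only $C^0$ convergence. However, the perturbation solves the elliptic system from the proof of [Joy00, Theorem 11.6.1], so interior estimates give smooth convergence off $Q$.

**Proposition 2.3.** *For small $t$ the following hold:*

1. $|\mathrm{Rm}|\leq C\varrho^{-2}$ *and* $\mathrm{inj}\geq\varrho/C$.
2. *For each $\varepsilon>0$ there are $\Lambda,\bar\rho>0$ such that, for small $t$, on $\{\Lambda t\leq r\leq2\bar\rho\}$ we have $r^2|\mathrm{Rm}|\leq\varepsilon$, and $g_t$ is $\varepsilon$–close in $C^0$ to the submersion metric on $\nu/\pm1$ with flat fibres.*
3. $\|w\|_{14/5}+\|w/\varrho\|_2\leq C(\|dw\|_2+\|w\|_2)$ *for all functions $w$.*
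4. *There is a $2$–form $\tau_t$ on $U\setminus Q$ such that $\zeta_t:=p^*\mathrm{vol}_S+d\tau_t$ extends smoothly to $U$. Moreover, $|\zeta_t-\phi_t|\leq C\varrho+o(1)$, and $|\tau_t|\leq Cr$ for $r\geq t$.*

*Proof.* A Ricci-flat metric which is $C^0$–close to the Euclidean metric on a ball has small curvature and controlled injectivity radius on the ball of half the radius [And90]. Together with (2.2), this gives (1) and (2).

The Sobolev inequality in (3) holds because $g_t$ is Ricci-flat with bounded diameter and with volume bounded below. The second term is controlled by the Hardy inequality on the Eguchi–Hanson fibres.

For (4) take $\tau_t:=\sum e^i\wedge\alpha_i$ with the vertical $1$–forms $\alpha_1:=-\frac14I\,df_a$ and $\alpha_2+i\alpha_3:=\frac12(z_1dz_2-z_2dz_1)$. The only singular term comes from $2a\log r$. It is a constant multiple of $t^2\lambda\wedge\theta$, where $\theta$ is the connection form of the circle bundle $S(\nu)\to\mathbf P(\nu)=Q$. Its differential is smooth because $d\lambda=0$. Differentiating $\tau_t$ vertically gives $-\sum e^i\wedge\omega_i$, and the remaining terms are $O(\varrho)$ by scaling. ∎

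### 2.2 Energy

Normalise the inner product on the Lie algebra so that $\delta_A:=-\langle F_A\wedge F_A\rangle$ represents $\Delta(E)$. A $G_2$–instanton satisfies $F_A\wedge\phi=-*F_A$. Hence it is Yang–Mills, and
$$\delta_A\wedge\phi=|F_A|^2\,\mathrm{vol}.\tag{2.4}$$

For $\phi=\phi_0$ write $F_A=d\beta\wedge B+F_X$. The instanton equation gives $F_X\wedge\operatorname{Re}\Omega=-*_XB$, and so $\delta_A\wedge\operatorname{Re}\Omega=2|B|^2\mathrm{vol}$. Therefore
$$\delta_A\wedge d\beta\wedge\omega=(|F_A|^2-2|B|^2)\,\mathrm{vol}.\tag{2.5}$$
If $B=0$, then the restriction of $A$ to each slice is HYM.

By Proposition 2.3(1), the usual **$\varepsilon$–regularity theorem** [Nak88, Tia00] holds uniformly on balls of radius $\rho\leq\varrho(y)/C$. That is, if $\rho^{-3}\int_{B_\rho(y)}|F_A|^2$ is small, then it bounds $\rho^4|F_A|^2(y)$ up to a constant.

## 3 Regularity along the exceptional set

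**Theorem 3.1.** *There are constants $\bar\rho,\varepsilon_1,C>0$ such that the following holds for $\rho_0\leq\bar\rho$ and all $t$ small in terms of $\rho_0$. Let $A$ be a $G_2$–instanton on a $\mathrm{PU}(n)$–bundle over $(U,\phi_t)$. If $\delta_A$ is exact and*
$$\int_{U_{2\rho_0}}|F_A|^2\leq\varepsilon_1\rho_0^3,$$
*then $|F_A|\leq C\rho_0^{-1/4}\varrho^{-7/4}$ on $U_{\rho_0}$.*

*Proof.* Set $W(\rho):=\int_{U_\rho}|F_A|^2$ and $w(\rho):=W(2\rho)-W(\rho)$. Let $\varepsilon$ be small; it is fixed in Step 2. Choose $\Lambda$ and $\bar\rho$ as in Proposition 2.3(2), and such that $|\zeta_t-\phi_t|\leq\varepsilon$ on $U_{2\bar\rho}$. The constant $\varepsilon_1$ is chosen last.

Call $\rho_*\in[\Lambda t,\rho_0/2]$ **good** if $r^2|F_A|\leq\varepsilon$ on $\{\rho_*\leq r\leq\rho_0\}$. By $\varepsilon$–regularity, $\rho_0/2$ is good. Let $\rho_*$ be good.

**Step 1.** *There is a constant $C_1$, independent of $\varepsilon$, such that*
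$$W(\rho)\leq C_1w(\rho)\quad\text{for }\rho_*\leq\rho\leq\rho_0/2.\tag{3.2}$$

Let $\chi=\chi(r)$ be a cut-off function equal to one on $U_\rho$ and supported in $U_{2\rho}$, with $|\chi'|\leq C/\rho$. The form $\chi(\zeta_t-p^*\mathrm{vol}_S)+d\chi\wedge\tau_t$ is closed and compactly supported. Since $\delta_A$ is exact, the two pair to zero. Together with (2.4) and Proposition 2.3(4), this gives
$$\tfrac12\int\chi|F_A|^2\leq\int\chi\,\delta_A\wedge\zeta_t\leq\int\chi\,\delta_A\wedge p^*\mathrm{vol}_S+Cw(\rho).\tag{3.3}$$

For $y\in S$ and $\rho'\in[\rho_*,\rho_0]$ set $D:=p^{-1}(y)\cap U_{\rho'}$. Modulo $\mathbf Z$, the number $2\int_D\delta_A$ is the Chern–Simons invariant of the pullback of $A$ to the double cover $S^3$ of $\partial D$. After rescaling to the unit sphere, this connection has curvature $O(\varepsilon)$. It therefore has a global gauge with $\|a\|_{W^{1,2}}\leq C\|F\|_{L^2}$ [Uhl82]. Consequently, for some $m\in\frac12\mathbf Z$,
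$$\Big|\int_D\delta_A-m\Big|\leq C\rho'\int_{\partial D}|F_A|^2\leq C\varepsilon^2.\tag{3.4}$$

The number $m$ is locally constant in $(y,\rho')$. Since $W(\rho_0)$ is small, each component of $S$ contains a point $y$ for which $\int_D\delta_A$ is small. Hence $m=0$ throughout. Integrating (3.4) against $-\chi'(\rho')\,d\rho'\,\mathrm{vol}_S$ bounds the last integral in (3.3) by $Cw(\rho)$. This proves (3.2).

We can rewrite (3.2) as $W(\rho)\leq2^{-\mu}W(2\rho)$, where $2^{-\mu}:=C_1/(1+C_1)$. Set $\gamma:=\min(\frac14,\frac\mu4)$.

**Step 2.** *If $\varepsilon$ is small in terms of $\gamma$, then for $2\rho_*\leq\rho\leq\rho_0/4$*
$$w(\rho)\leq C(\rho/\rho_*)^{2\gamma}W(2\rho_*)+C(\rho/\rho_0)^{4-2\gamma}W(\rho_0).\tag{3.5}$$

On $\{\rho_*\leq r\leq\rho_0\}$, the Bochner formula shows that $u:=|F_A|$ weakly satisfies $d^*du\leq C\varepsilon r^{-2}u$. Thus, for every Lipschitz function $\eta$ supported in this region,
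$$(1-C\varepsilon)\int\frac{\eta^2u^2}{r^2}\leq\int|d(\eta u)|^2\leq\int\Big(|d\eta|^2+C\varepsilon\frac{\eta^2}{r^2}\Big)u^2.$$
The first inequality is the sharp Hardy inequality on $\mathbf R^4$, applied fibrewise.

Take the Agmon weight $\eta:=\eta_0\min(r/\rho,\rho/r)^{1-\gamma}$, where $\eta_0$ is a cut-off function equal to one for $2\rho_*\leq r\leq\rho_0/2$. Since $(1-\gamma)^2<1$, all terms on the right which do not involve $d\eta_0$ can be absorbed. What remains is
$$\rho^{-2}w(\rho)\leq C(\rho_*/\rho)^{2-2\gamma}\rho_*^{-2}W(2\rho_*)+C(\rho/\rho_0)^{2-2\gamma}\rho_0^{-2}W(\rho_0).$$
This is (3.5).

**Step 3.** *We have $W(2\rho_*)\leq C(\rho_*/\rho_0)^{7/2}W(\rho_0)$.*

Let $M$ be a power of two with $M\rho_*\leq\rho_0/4$. By the two previous steps,
$$W(2\rho_*)\leq CM^{-\mu}w(M\rho_*)\leq CM^{2\gamma-\mu}W(2\rho_*)+C(M\rho_*/\rho_0)^{7/2}W(\rho_0).$$
Fix $M$ so large that the first term on the right can be absorbed. If $M\rho_*>\rho_0/4$ for this $M$, then the assertion is trivial.

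**Step 4.** *We complete the proof.*

By Step 3, $\rho_*^{-3}W(2\rho_*)\leq C\varepsilon_1(\rho_*/\rho_0)^{1/2}$. Hence $\varepsilon$–regularity gives
$$r^4|F_A|^2\leq C\varepsilon_1(r/\rho_0)^{1/2}\quad\text{for }\rho_*/2\leq r\leq\rho_*.$$
If $\varepsilon_1$ is small, it follows that $\rho_*/2$ is good, provided it is at least $\Lambda t$. By induction we reach a good radius $\rho_*<2\Lambda t$.

On the remaining set $U_{\rho_*}$ the function $\varrho$ is comparable to $t$, and $t^{-3}W(2\rho_*)\leq C\Lambda^{7/2}\varepsilon_1(t/\rho_0)^{1/2}$. A final application of $\varepsilon$–regularity gives the estimate there. ∎

## 4 From $G_2$–instantons to stable bundles

From now on $(n,\ell,\Delta)$ is minimal. Pulling back to $S^1\times X$ turns each $x\in\mathscr N$ into a $G_2$–instanton $A_x$ on an orbifold bundle $E_x\to Y_0$ with trivial isotropy along $S$.

We use the following result. Here and below, a $\mathrm{PU}(n)$–connection with $w_2=\ell\bmod n$ is lifted to a unitary connection which induces the HYM connection on the line bundle with $c_1=\ell$.

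**Theorem 4.1** ([BS94, Theorems 2 and 3], [SW15, Section 3]). *Let $A$ be a HYM connection with finite energy, defined on the complement of a closed subset of $X$ with finite $2$–dimensional Hausdorff measure. Its holomorphic bundle extends to a polystable reflexive sheaf $\mathscr F$. The connection extends smoothly wherever $\mathscr F$ is locally free, and $\int_X\delta_A\wedge\omega=\Delta(\mathscr F)\cdot\omega$.*

**Theorem 4.2.** *Let $t_i\to0$ and $[A_i]\in\mathscr M_{t_i}$. After passing to a subsequence, there is an $x\in\mathscr N$ such that $A_i\to A_x$ in $C^\infty_{\rm loc}(Y_0\setminus S)$, up to bundle isomorphisms. Moreover, $|F_{A_i}|\leq K\varrho^{-7/4}$ on $Y$ for some constant $K$.*

*Proof.* **Step 1.** *We have $\|F_{A_i}\|_2^2\to\Delta\cdot\omega$, and $B_i:=i_{\partial_\beta}F_{A_i}\to0$ in $L^2_{\rm loc}(Y_0\setminus S)$.*

Represent $\Delta$ by a $\sigma$–invariant form $\delta$ which vanishes near the $3$–manifold $X^\sigma$. It defines a form on $Y$ which is cohomologous to $\delta_{A_i}$. In particular, $\delta_{A_i}$ is exact on $U$ if $\rho_1$ is small. By (2.2) and (2.4),
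$$\|F_{A_i}\|_2^2=\int_Y\delta\wedge\phi_{t_i}\to\int_{Y_0}\delta\wedge\phi_0=\Delta\cdot\omega.$$

Near $S$ we have $d\beta\wedge\omega=d(\beta'\omega)$, where $\beta'=\beta$ or $\beta'=\beta-1$. The form $\beta'\omega$ is $\mathbf Z_2$–invariant and $O(r)$. Given a small $\eta>0$, choose a logarithmic cut-off function $h=h(r)\in[0,1]$ which vanishes near $r=0$, equals one for $r\geq\eta$, and satisfies $r|h'|\leq\eta$.

Set $\Theta:=d(h\beta'\omega)$ near $S$ and $\Theta:=d\beta\wedge\omega$ elsewhere. This is a closed form on $Y$, and $\Theta=h\,d\beta\wedge\omega+O(\eta)$. Since $\phi_{t_i}\to\phi_0$ uniformly on its support, (2.5) gives
$$\Delta\cdot\omega=\int_Y\delta_{A_i}\wedge\Theta\leq\|F_{A_i}\|_2^2-2\int_Yh|B_i|^2+C\eta+o(1).$$
As $\eta$ is arbitrary, the assertion follows.

**Step 2.** *No energy is lost in the limit.*

We apply the compactness theorem of Uhlenbeck and Nakajima [Nak88, Tia00]. A subsequence converges smoothly, up to gauge, to a $G_2$–instanton $A_\infty$ outside a closed set $Z\subset Y_0\setminus S$. The set $Z$ has locally finite $3$–dimensional Hausdorff measure. It consists of the points at which the limit of the measures $|F_{A_i}|^2\mathrm{vol}$ has positive $3$–dimensional density. By Step 1, $i_{\partial_\beta}F_{A_\infty}=0$.

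For almost every $\beta\in(0,1)$, the slice $\{\beta\}\times X$ meets $Z$ in a set of finite $2$–dimensional measure, and $A_\infty$ has finite energy on it. Theorem 4.1 yields polystable reflexive sheaves $\mathscr F_\beta$ with $c_1=\ell$ and
$$\int_0^1\Delta(\mathscr F_\beta)\cdot\omega\;d\beta=\int_{Y_0}|F_{A_\infty}|^2\leq\Delta\cdot\omega.$$
By minimality, the integrand is at least $\Delta\cdot\omega$. Hence equality holds, and almost every $\mathscr F_\beta$ is a stable bundle. Fix one of them, $\mathscr E:=\mathscr F_{\beta_0}$. Since the total energies converge,
$$|F_{A_i}|^2\mathrm{vol}\to|F_{A_\infty}|^2\mathrm{vol}\quad\text{as measures on }Y_0.\tag{4.3}$$

**Step 3.** *$Z$ is empty, and $A_\infty$ is the pullback of the HYM connection on $\mathscr E$.*

We lift $A_\infty$ to $S^1\times X$. By the Bianchi identity, $|F_{A_\infty}|$ is constant along every circle $S^1\times\{y\}$ which avoids $Z\cup S$. Almost all circles do so. Since $A_\infty$ extends smoothly on the slice $\beta=\beta_0$, the function $|F_{A_\infty}|$ is bounded. By (4.3), $Z=\emptyset$. In particular, the convergence is smooth on $X$, and so $\Delta(\mathscr E)=\Delta$.

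We now use three times that a parallel bundle isomorphism extends across a submanifold of codimension at least three.

- The holonomy around the circles is a parallel gauge transformation over $X\setminus X^\sigma$. It extends to $X$, and hence it is trivial.
- Parallel transport therefore identifies $A_\infty$ with the pullback connection over $S^1\times(X\setminus X^\sigma)$. This identification extends to $(S^1\times X)\setminus S$.
- The lift of the $\mathbf Z_2$–action extends across $S$. Thus $\sigma$ lifts, preserving the HYM connection on $\mathscr E$.

**Step 4.** *The curvature bound holds, and $\mathscr E$ is definite.*

By (4.3), $\limsup\int_{U_{2\rho_0}}|F_{A_i}|^2\leq C\rho_0^4$. Hence Theorem 3.1 applies for some fixed small $\rho_0$. Together with the smooth convergence outside $U_{\rho_0}$, it gives $|F_{A_i}|\leq K\varrho^{-7/4}$.

Consider a complex line in a fibre of $\nu$. Its circle of radius $\rho$ projects to a loop in $Y$, which bounds a disc in the proper transform of the line. The holonomy of $A_i$ around this loop differs from the identity by at most $C\int_{\rm disc}|F_{A_i}|\leq CK\rho^{1/4}$. The same is therefore true of $A_\infty$. As $\rho\to0$, this holonomy converges to the action of $\mathbf Z_2$ on the fibre over $S$. Hence that action is trivial. ∎

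*Remark 4.4.* Steps 1 to 3 also apply directly to instantons over $Y_0$. They show that $\mathscr N$ is compact. They also show that it is the moduli space of all $G_2$–instantons over $Y_0$ with trivial isotropy and the given characteristic classes.

## 5 Gluing and its converse

For a connection $A$ and $\underline a=(\xi,a)\in(\Omega^0\oplus\Omega^1)(\mathfrak g_E)$ set
$$L_A\underline a:=\big(d_A^*a,\ d_A\xi+*(d_Aa\wedge\psi)\big).$$
This is the Dirac operator twisted by $A$. An instanton is **irreducible** if $d_A$ is injective on $\Omega^0(\mathfrak g_E)$. In this case $\ker L_A$ is its space of infinitesimal deformations, and $A$ is **unobstructed** if this space vanishes.

### 5.1 Kuranishi charts

**Definition 5.1.** A **Kuranishi chart** for $\mathscr N$ consists of the following data.

- A compact manifold with boundary $\mathscr K$, embedded in the space of gauge equivalence classes of smooth connections with trivial stabiliser over $Y_0$. It contains $\mathscr N$ in its interior, and each of its components meets $\mathscr N$. We write $A_x$ for the connection corresponding to $x\in\mathscr K$, and $T_x\subset\ker d_{A_x}^*$ for the tangent space.
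- A vector bundle $O\to\mathscr K$ of rank $\dim\mathscr K$ with fibres $O_x\subset\Omega^1(Y_0,\mathfrak g_{E_x})$.

We require that $s(x):=-*(F_{A_x}\wedge\psi_0)$ lie in $O_x$. We also require that $L_{A_x}\underline a+v=0$, with $v\in O_x$ and $\underline a\perp T_x$, have only the trivial solution.

By Remark 4.4, $s^{-1}(0)=\mathscr N$.

Charts exist by the usual finite-dimensional reduction; cf. [DK90, Section 4.2]. The instanton equation is a Fredholm section of index zero of the bundle with fibres $\ker d_A^*$. Near the compact set $\mathscr N$, choose a subbundle $O$ of finite rank which surjects onto the cokernels along $\mathscr N$. Take $\mathscr K$ to be a small neighbourhood of $\mathscr N$ in $\{[A]:*(F_A\wedge\psi_0)\in O\}$.

For $x=[\mathscr E]\in\mathscr N$, the space $\ker L_{A_x}$ is the $\sigma$–invariant part of $H^1(X,\mathscr End_0\,\mathscr E)$; see [SEW15, Sections 3.2 and 4.1]. Thus, in cases (2) and (3) of Theorem 1.4, we can take $\mathscr K=\mathscr N$, $O=T\mathscr N$ and $s=0$.

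Let $\kappa\colon Y\to Y_0$ be the map which is the identity for $r\geq2t$, equals $p$ for $r\leq t$, and interpolates radially in between. Its differential is uniformly bounded. Because the isotropy is trivial, $\kappa^*E_x$ is a smooth bundle, and it has the required characteristic classes. Set
$$\tilde A_x:=\kappa^*A_x\quad\text{and}\quad e_x:=*(F_{\tilde A_x}\wedge\psi_t).$$
The curvature of $\tilde A_x$ is uniformly bounded. The form $e_x+\kappa^*s(x)$ is bounded and tends to zero locally uniformly off $Q$. Hence
$$\|e_x+\kappa^*s(x)\|_8=o(1)\tag{5.2}$$
uniformly in $x$. In local families, the same holds for its derivative with respect to $x$. Finally, denote by $\Pi_xa\in T_x^*$ the functional $k\mapsto\langle a,\kappa^*k\rangle_{L^2}$.

### 5.2 Linear analysis

**Proposition 5.3.** *Let $V\to Y$ be a Euclidean vector bundle of fixed rank, with a connection satisfying $|F|\leq K\varrho^{-7/4}$. Let $L$ be the Dirac operator twisted by $V$. Then*
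$$\|u\|_\infty+\|\nabla u\|_2\leq C_K\big(\|Lu\|_8+\|u\|_2\big).$$

*Proof.* Set $f:=Lu$. Since $g_t$ is Ricci-flat, $L^2=\nabla^*\nabla+F\cdot$. Pair this identity with $|u|^{2j-2}u$, where $j\geq1$. For $w:=|u|^j$, Kato's inequality gives
$$\int|dw|^2\leq Cj^2\int\big(|f|^2|u|^{2j-2}+|F|w^2\big).$$
We have $j^2\varrho^{-7/4}\leq\varepsilon\varrho^{-2}+C_\varepsilon j^{16}$. By Proposition 2.3(3), the curvature term can therefore be absorbed at the cost of $Cj^{16}\int w^2$. For $j=1$, the same computation bounds $\|\nabla u\|_2$.

Set $v:=\max(|u|,\|f\|_8)$. The Hölder and Sobolev inequalities give $\|v^j\|_{14/5}\leq Cj^8\|v^j\|_{8/3}$. Since $14/5>8/3$, Moser iteration yields $\|v\|_\infty\leq C\|v\|_{8/3}$. By interpolation, $\|v\|_\infty\leq C\|v\|_2$. ∎

**Proposition 5.4.** *For small $t$, all $x\in\mathscr K$ and all $v\in O_x$,*
$$\|\underline a\|_\infty+|v|\leq C\big(\|L_{\tilde A_x}\underline a+\kappa^*v\|_8+|\Pi_xa|\big).$$
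*The operator $(\underline a,v)\mapsto(L_{\tilde A_x}\underline a+\kappa^*v,\Pi_xa)$ is invertible.*

*Proof.* By Proposition 5.3, it suffices to bound $\|\underline a\|_2+|v|$. Suppose there is a sequence with $t\to0$ along which this quantity equals one and the right-hand side tends to zero. Then $\underline a$ is bounded in $L^\infty\cap W^{1,2}$. Since $\mathrm{vol}(U_\rho)=O(\varrho^4)$, a subsequence converges in $L^2$ without loss of norm.

The limit is a bounded solution of $L_{A_x}\underline a+v=0$ on $Y_0\setminus S$ with $\underline a\perp T_x$. It extends smoothly across $S$, which has codimension four. This contradicts Definition 5.1. Invertibility follows because the index is zero. ∎

### 5.3 Construction of $s_t$

For $x\in\mathscr K$ consider the following equations for $(\underline a,v)$:
$$d_{\tilde A_x}^*a=0,\qquad\Pi_xa=0,\qquad*(F_{\tilde A_x+a}\wedge\psi_t)+d_{\tilde A_x+a}\xi+\kappa^*v=0.\tag{5.5}$$
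They say that $\Pi_xa=0$ and $L_{\tilde A_x}\underline a+\kappa^*v+\mathcal Q(\underline a)+e_x=0$. Here $\mathcal Q$ is a pointwise quadratic map with bounded coefficients.

By (5.2), Proposition 5.4 and Banach's fixed-point theorem, there is an $\varepsilon_2>0$ such that, for small $t$, (5.5) has a unique solution with $\|\underline a\|_\infty\leq\varepsilon_2$. This solution is smooth, depends smoothly on $x$, and satisfies
$$\|\underline a\|_\infty+|v-s(x)|=o(1).\tag{5.6}$$
Differentiating (5.5) with respect to $x$ only produces bounded operators of order zero. Hence (5.6) also holds for the first derivatives with respect to $x$. We define
$$s_t(x):=v\quad\text{and}\quad A_{t,x}:=\tilde A_x+a.$$

Proposition 5.4, applied to $(\xi,0)$, shows that $d_{A_{t,x}}$ is injective on $\Omega^0$. If $s_t(x)=0$, then the Bianchi identity gives $d_{A_{t,x}}\xi=0$. Thus $\xi=0$, and $A_{t,x}$ is an irreducible $G_2$–instanton. We obtain a continuous map
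$$s_t^{-1}(0)\to\mathscr M_t.\tag{5.7}$$

### 5.4 Gauge fixing

**Proposition 5.8.** *In the situation of Theorem 4.2, let $x_i\in\mathscr K$ be any sequence converging to $x$. For large $i$, the bundle of $A_i$ can be identified with $\kappa^*E_{x_i}$ in such a way that*
$$A_i=\tilde A_{x_i}+a_i,\qquad d_{\tilde A_{x_i}}^*a_i=0\quad\text{and}\quad\|a_i\|_\infty\to0.$$

*Proof.* Write $\tilde A:=\tilde A_{x_i}$ and $e:=e_{x_i}$. Since $s(x)=0$, (5.2) gives $\|e\|_8\to0$.

**Step 1.** *There are identifications for which $\|a_i\|_\infty+\|d_{\tilde A}^*a_i\|_8\to0$.*

Let $V$ be the bundle of linear maps between the two adjoint bundles, with the connection induced by $\tilde A$ and $A_i$. Proposition 5.3 applies to $V$, by Theorem 4.2. The fibrewise isomorphisms of principal bundles form a subbundle $P\subset V$ with compact fibres, which is invariant under parallel transport.

Theorem 4.2 provides sections of $P$ over $\{r\geq\rho_i\}$ which are almost parallel; here $\rho_i\to0$ slowly. Cut them off in $\{\rho_i\leq r\leq2\rho_i\}$. Since $S$ has codimension four, this gives bounded sections $u_i^0$ of $V$ with $\|\nabla u^0_i\|_2\to0$. Set
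$$u_i:=(1+\nabla^*\nabla)^{-1}u_i^0.$$
By the maximum principle, $u_i$ is bounded. It minimises $\|u-u_i^0\|_2^2+\|\nabla u\|_2^2$, so this quantity tends to zero. Hence $\nabla^*\nabla u_i=u_i^0-u_i\to0$ in $L^8$.

Because $A_i$ is an instanton,
$$L(0,\nabla u_i)=\big(\nabla^*\nabla u_i,\ -u_i\circ\operatorname{ad}e\big)\to0\quad\text{in }L^8.$$
Proposition 5.3 gives $\|\nabla u_i\|_\infty\to0$. The distance from $u_i$ to $P$ therefore has Lipschitz constant tending to zero. It also tends to zero in $L^2$, and hence it does so uniformly.

Projecting $u_i$ to the nearest point of $P$ gives a global isomorphism. By the chain rule, $|a_i|\leq C|\nabla u_i|$ and $|d_{\tilde A}^*a_i|\leq C(|\nabla^*\nabla u_i|+|\nabla u_i|^2)$.

**Step 2.** *We pass to Coulomb gauge.*

For $\eta\in\Omega^0(\mathfrak g_E)$ we have $L_{\tilde A}(0,d_{\tilde A}\eta)=(d_{\tilde A}^*d_{\tilde A}\eta,[e,\eta])$. Proposition 5.4 gives $\|\eta\|_\infty\leq C\|d_{\tilde A}\eta\|_8$. Moreover, $\|d_{\tilde A}\eta\|_2^2\leq\|d_{\tilde A}^*d_{\tilde A}\eta\|_2\|\eta\|_2$. Inserting these facts into Proposition 5.3 yields
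$$\|\eta\|_\infty+\|d_{\tilde A}\eta\|_\infty\leq C\|d_{\tilde A}^*d_{\tilde A}\eta\|_8.$$

The Coulomb condition for $\exp(\eta)^*A_i$ has the form $d_{\tilde A}^*d_{\tilde A}\eta+d_{\tilde A}^*a_i+R=0$, where
$$|R|\leq C|\eta|\big(|d_{\tilde A}^*d_{\tilde A}\eta|+|d_{\tilde A}^*a_i|\big)+C|d_{\tilde A}\eta|\big(|d_{\tilde A}\eta|+|a_i|\big).$$
The corresponding Lipschitz estimates hold as well. Banach's fixed-point theorem, in the norm $\|d_{\tilde A}^*d_{\tilde A}\eta\|_8$, gives a solution whose norm tends to zero. ∎

**Proposition 5.9.** *Let $t$ be small and $x,x'\in\mathscr K$. Let $g\colon\kappa^*E_x\to\kappa^*E_{x'}$ be an isomorphism, and set $b:=g^*\tilde A_{x'}-\tilde A_x$. Then $\operatorname{dist}(x,x')\leq C\|b\|_2$. Moreover, if $d_{\tilde A_x}^*a=0$, and either $\Pi_xa=0$ or $x'=x$, then*
$$|\langle a,b\rangle_{L^2}|\leq C\|a\|_\infty\|b\|_2^2.$$

*Proof.* Both assertions are trivial if $\|b\|_2$ is bounded below. It therefore suffices to prove them along sequences with $t\to0$ and $\|b\|_2\to0$.

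A subsequence of the $g$ converges off $S$ to a parallel isomorphism. Hence $x$ and $x'$ have the same limit $x_\infty$. We can thus write $A_{x'}=A_x+k+O(|k|^2)$, with $k\in T_x$ and $|k|$ comparable to $\operatorname{dist}(x,x')$. Since the stabiliser of $A_{x_\infty}$ is trivial, $g\to1$ in $L^2$. In the adjoint representation,
$$gb=d_{\tilde A_x}g+\big(\kappa^*k+O(|k|^2)\big)g.\tag{5.10}$$

We claim that $m:=\|g-1\|_2+|k|\leq C\|b\|_2$. Suppose instead that $\|b\|_2/m\to0$. By (5.10), $(g-1)/m$ is bounded in $W^{1,2}$, and hence in $L^{14/5}$. A subsequence therefore converges in $L^2$, without loss of norm, to some $\eta$. We can also assume that $k/m\to k_\infty$.

Since $g\to1$ takes values in the group, $\eta$ takes values in its Lie algebra. By (5.10), $d_{A_{x_\infty}}\eta+k_\infty=0$. But $k_\infty$ is coclosed and $A_{x_\infty}$ is irreducible, so $\eta$ and $k_\infty$ both vanish. This contradicts $\|\eta\|_2+|k_\infty|=1$ and proves the claim.

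It now follows from (5.10) that $b=d_{\tilde A_x}g+\kappa^*k+R$ with $\|R\|_1\leq C\|b\|_2^2$. The first two terms are orthogonal to $a$. ∎

The same compactness argument proves the linear version of the claim:
$$\|\eta\|_2+\|d_{\tilde A_x}\eta\|_2+|k|\leq C\|d_{\tilde A_x}\eta+\kappa^*k\|_2\quad\text{for }\eta\in\Omega^0(\mathfrak g_E),\ k\in T_x.\tag{5.11}$$

### 5.5 Proof of Theorem 1.4

For a connection $A$ over $Y$ and $x\in\mathscr K$, set
$$D_A(x):=\inf_g\|g^*A-\tilde A_x\|_2.$$
This function is continuous on those components of $\mathscr K$ for which a bundle isomorphism $g$ exists, and infinite on the others.

**Step 1.** *The map (5.7) is injective.*

Let $A=A_{t,x}=\tilde A_x+a$, and let $b$ be as in Proposition 5.9. By (5.6),
$$\|a-b\|_2^2\geq\|a\|_2^2+\tfrac12\|b\|_2^2\geq\|a\|_2^2+C^{-1}\operatorname{dist}(x,x')^2.$$
Hence $x$ is the unique minimum of $D_A$. In particular, it is determined by $[A]$.

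**Step 2.** *The map (5.7) is surjective for small $t$.*

Suppose that $t_i\to0$ and that $[A_i]\in\mathscr M_{t_i}$ is not in the image. Let $x\in\mathscr N$ be the limit provided by Theorem 4.2. By Proposition 5.8, $D_{A_i}(x)\to0$.

Let $x_i$ be a minimum of $D_{A_i}$. By the triangle inequality and Proposition 5.9, $x_i\to x$. In particular, $x_i$ is an interior point of $\mathscr K$. Write $A_i=\tilde A_{x_i}+a_i$ as in Proposition 5.8. The case $x'=x$ of Proposition 5.9 shows that $\|a_i\|_2=D_{A_i}(x_i)$.

Therefore $x'\mapsto\|A_i-\tilde A_{x'}\|_2^2$ has a minimum at $x_i$. Its first variation gives $\Pi_{x_i}a_i=0$. Thus $\underline a=(0,a_i)$ and $v=0$ solve (5.5). By uniqueness, $s_{t_i}(x_i)=0$ and $A_i=A_{t_i,x_i}$, which is a contradiction.

Since $s_t^{-1}(0)$ is compact and $\mathscr M_t$ is Hausdorff, (5.7) is a homeomorphism.

**Step 3.** *If $s_t(x)=0$ and $A:=A_{t,x}$, then $\ker L_A\cong\ker ds_t(x)$.*

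Denote the derivatives of $A_{t,x}$ and $\xi$ in the direction $k\in T_x$ by $\dot A_k$ and $\dot\xi_k$. Differentiating (5.5) gives
$$*(d_A\dot A_k\wedge\psi_t)+d_A\dot\xi_k+\kappa^*ds_t(k)=0.$$
By (5.6), (5.11) and an index count, every $b\in\Omega^1(\mathfrak g_E)$ can be written uniquely as
$$b=\dot A_k+d_A\eta+b'\quad\text{with}\quad d_{\tilde A_x}^*b'=0\text{ and }\Pi_xb'=0.$$

Suppose that $d_Ab\wedge\psi_t=0$. Then the pair $\big((-\dot\xi_k,b'),-ds_t(k)\big)$ lies in the kernel of a small perturbation of the operator in Proposition 5.4. Hence $b'=0$ and $ds_t(k)=0$.

Conversely, if $ds_t(k)=0$, then the Bianchi identity gives $d_A\dot\xi_k=0$, and so $d_A\dot A_k\wedge\psi_t=0$. Thus $\ker ds_t(x)$ is isomorphic to $\{b:d_Ab\wedge\psi_t=0\}/\operatorname{im}d_A\cong\ker L_A$.

Assertion (1) follows because $s_t\to s$ and $s$ has no zeros on $\partial\mathscr K$. Assertions (2) and (3) follow by using the chart $(\mathscr N,T\mathscr N,0)$. ∎

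## 6 Spinor bundles over $K3$ fibrations

We now prove Theorem 1.5.

### 6.1 The $3$–folds

Let $q_0:=x_1^2+\dots+x_4^2-x_5^2$. Choose a real cubic $h_0$ such that $\{q_0=h_0=0\}\subset\mathbf P^4$ is smooth and has real points. Let $q$ and $h$ be generic real polynomials of bidegrees $(k,2)$ and $(2-k,3)$, close to
$$(z_0^2+z_1^2)^{k/2}q_0\quad\text{and}\quad(z_0^2+z_1^2)^{1-k/2}h_0$$
respectively. Set $X:=\{q=h=0\}\subset\mathbf P^1\times\mathbf P^4$, and let $\sigma$ be complex conjugation.

By the theorems of Bertini and Lefschetz, $X$ is a smooth simply-connected Calabi–Yau $3$–fold. The group $H^2(X;\mathbf Z)$ is generated by the hyperplane class $H$ of $\mathbf P^4$ and the class $f$ of a fibre of $\varpi\colon X\to\mathbf P^1$. We have $f^2=0$, $H^2f=6$ and $d:=H^3>0$.

The fibres of $\varpi$ form a generic conic in a very ample linear system on a smooth quadric or cubic $3$–fold. Hence $\varpi$ is a Lefschetz $K3$ fibration. The determinant of the quadric $q_z$ has $5k$ simple zeros in $\mathbf P^1$, and the fibres over them are smooth. We call these fibres **special**. Over $\mathbf{RP}^1$, all fibres are smooth and have real points, and $q_z$ has signature $(4,1)$. In particular, no special fibre is real.

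**Theorem 6.1** ([CPS26, Theorem 1.1]). *Let $X\to\mathbf P^1$ be a real Lefschetz $K3$ fibration of a Calabi–Yau $3$–fold, with $X^\sigma\neq\emptyset$ and without real critical values. Let $[\omega_X]$ be a Kähler class with $\sigma^*[\omega_X]=-[\omega_X]$. For $m\gg1$, the real locus carries a nowhere vanishing harmonic $1$–form with respect to the Ricci-flat metric in the class $[\omega_X]+mf$.*

Thus $X$ is resolvable for the Kähler class $\omega_m:=H+mf$ with $m\gg1$.

### 6.2 The bundles

Over a small disc in $\mathbf P^1$ we can change coordinates so that $q=x_1x_2-x_3x_4+zx_5^2$. Here $z$ is a local coordinate if the disc is centred at a special point, and $z=1$ otherwise.

Map the quadrics to $\mathrm{Gr}(2,4)=\{p_{12}p_{34}-p_{13}p_{24}+p_{14}p_{23}=0\}$ by
$$(p_{12},p_{34},p_{13},p_{24})=(x_1,x_2,x_3,x_4)\quad\text{and}\quad(p_{14},p_{23})=(x_5,zx_5)\ \text{ or }\ (zx_5,x_5).$$
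Denote the two pullbacks of the tautological bundle by $\mathscr U^+,\mathscr U^-\subset\mathscr O^{\oplus4}$. On each fibre $\Sigma$ they have $c_1=-H$, $c_2=3$ and slope $-3$.

The matrices $\operatorname{diag}(z,1,1,z)$ and $\operatorname{diag}(1,z,z,1)$ induce maps $\mathscr U^+\to\mathscr U^-\to\mathscr U^+$. Each has determinant $z$, and their composition is $z$. Near a special fibre this yields an infinite chain
$$\cdots\subset z\mathscr U^+\subset\mathscr U^-\subset\mathscr U^+\subset z^{-1}\mathscr U^-\subset\cdots.\tag{6.2}$$
The two rulings of the singular quadric cut out pencils of plane cubics $E_1$ and $E_2$ on the special fibre $\Sigma$, with $E_1+E_2=H$. Setting $z=0$ in the matrices gives exact sequences
$$0\to\mathscr O(-E_1)\to\mathscr U^+|_\Sigma\to\mathscr O(-E_2)\to0,\qquad0\to\mathscr O(-E_2)\to\mathscr U^-|_\Sigma\to\mathscr O(-E_1)\to0.\tag{6.3}$$
In each case the line subbundle is the image of the preceding member of (6.2).

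**Lemma 6.4.** *If $\Sigma$ is not special, then $\mathscr U^\pm|_\Sigma$ is stable. If $\Sigma$ is special, then the line subbundle in (6.3) is the only saturated subsheaf of rank one with degree at least $-3$. In both cases $H^*(\Sigma,\mathscr End_0\,\mathscr U^\pm)=0$.*

*Proof.* Suppose that $\Sigma$ is not special. A destabilising subsheaf gives a map $\mathscr O(-D)\to\mathscr U^\pm\subset\mathscr O^{\oplus4}$ on the minimal resolution of $\Sigma$, with $D\cdot H\leq3$. If the resulting linear system has no moving part, then all the planes $\mathscr U^\pm_y$ contain a fixed vector. This is impossible, since $\Sigma$ spans $\mathbf P^4$.

The moving part $D'$ is nef, and $6D'^2\leq9$ by the Hodge index theorem. Thus $D'^2=0$, and $D'$ is a multiple of an elliptic pencil of degree at most three. Its members are plane cubics, and their planes must lie in the quadric. However, a smooth quadric in $\mathbf P^4$ contains no plane.

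Now suppose that $\Sigma$ is special. If (6.3) were split, then the Plücker coordinates would lie in $H^0(\mathscr O(E_1))\cdot H^0(\mathscr O(E_2))$. This space has dimension at most four, whereas they span a space of dimension five. A second saturated subsheaf of degree at least $-3$ would map isomorphically to the quotient and split the sequence.

In both cases it follows that $\mathscr U^\pm|_\Sigma$ is simple. By Serre duality, $h^0=h^2=0$ for its trace-free endomorphisms. Their Euler characteristic is $6-(4c_2-c_1^2)=0$. ∎

Away from the special fibres, $\mathbf P(\mathscr U^\pm)$ is canonically the bundle of lines in the quadric $\{q_z=0\}$ through a given point. For each choice $\epsilon$ of one of the two pencils on every special fibre, the local $\mathbf P^1$–bundles therefore glue. Since the restrictions to the fibres are simple and $H^2(\mathbf P^1,\mathscr O^*)=0$, the result is $\mathbf P(\mathscr E_\epsilon)$ for a vector bundle $\mathscr E_\epsilon$. This bundle is unique up to twisting by multiples of $f$.

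By Lemma 6.4, the $2^{5k}$ bundles $\mathscr E_\epsilon$ are distinct up to twisting. By the Leray spectral sequence,
$$H^*(X,\mathscr End_0\,\mathscr E_\epsilon)=0.\tag{6.5}$$

We will use the following consequence of the Grothendieck–Riemann–Roch theorem. Suppose that $\mathscr E'\subset\mathscr F$ have rank two and $c_1\cdot H\cdot f=-6$. Suppose that the quotient is filtered by torsion-free sheaves $\mathscr G_j$ of rank one on fibres. Each of them adds $f$ to $c_1$ and $\deg\mathscr G_j$ to $\mathrm{ch}_2\cdot H$. Since the discriminant is $c_1^2-4\,\mathrm{ch}_2$,
$$\Delta(\mathscr F)\cdot H=\Delta(\mathscr E')\cdot H+4\sum_j(-3-\deg\mathscr G_j).\tag{6.6}$$

In particular, by (6.2) and (6.3), changing $\epsilon$ on one fibre changes $c_1$ by $f$ modulo two, and does not change the discriminant. Set $\Delta:=\Delta(\mathscr E_\epsilon)$ and $a:=\Delta\cdot H$. Note that $\Delta\cdot f=6$.

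**Proposition 6.7.** *Let $\mathscr F$ be a reflexive sheaf which is isomorphic to $\mathscr U^\pm$ on the general fibre. Then $\Delta(\mathscr F)\cdot H\geq a$. Equality holds only if $\mathscr F\cong\mathscr E_\epsilon(jf)$ for some $\epsilon$ and $j$.*

*Proof.* The sheaf $\varpi_*\mathscr Hom(\mathscr E_\epsilon,\mathscr F)$ has rank one. A rational section of it identifies $\mathscr E_\epsilon$ with $\mathscr F$ away from finitely many fibres.

Near each special fibre, take the largest member of the chain (6.2) which is contained in $\mathscr F$. Near every other fibre $\{z=0\}$, do the same with the chain $(z^j\mathscr U^+)_{j\in\mathbf Z}$. These sheaves glue to a subsheaf $\mathscr E'\subset\mathscr F$, which is a twist of some $\mathscr E_{\epsilon'}$.

Along a fibre $\Sigma=\{z=0\}$, the quotient $\mathscr F/\mathscr E'$ is filtered by
$$\mathscr G_j:=(\mathscr F\cap z^{-j}\mathscr E')/(\mathscr F\cap z^{1-j}\mathscr E'),\qquad j\geq1.$$
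Multiplication by $z^j$ realises these as a decreasing sequence of subsheaves of $\mathscr E'|_\Sigma$.

Suppose that $\mathscr G_1$ has rank two, or has rank one and degree at least $-3$. By Lemma 6.4, $\mathscr F$ then contains the next member of the chain at the generic point of $\Sigma$. By reflexivity it does so everywhere, contrary to the choice of $\mathscr E'$. Hence every non-zero $\mathscr G_j$ has rank one and degree less than $-3$. The assertion follows from (6.6). ∎

### 6.3 Minimality

Since $\sigma$ permutes the special fibres freely, there are exactly $2^{5k/2}$ choices $\epsilon$ which are invariant under $\sigma$. Any two of them differ on an even number of fibres. After twisting, the corresponding bundles therefore have the same first Chern class $\ell$.

**Proposition 6.8.** *Let $m>\max(0,a/4)$. Then all $\mathscr E_\epsilon$ are $\omega_m$–stable. Moreover, every $\omega_m$–semistable reflexive sheaf $\mathscr F$ of rank two with $c_1=\ell$ and $\Delta(\mathscr F)\cdot\omega_m\leq a+6m$ is a twist of some $\mathscr E_\epsilon$. In particular, $(2,\ell,\Delta)$ is minimal.*

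*Proof.* Let $\mathscr F$ be reflexive of rank two with $c_1\equiv-H$ modulo $f$. Let $\mathscr L\subset\mathscr F$ be saturated of rank one, and write
$$\xi:=2c_1(\mathscr L)-c_1(\mathscr F)=uH+vf.$$
Then $u$ is odd, and $\Delta(\mathscr F)+\xi^2$ is effective. For every $m'>0$,
$$\xi\cdot\omega_{m'}^2=u(d+12m')+6v\quad\text{and}\quad\xi^2\cdot\omega_{m'}=u^2(d+6m')+12uv.$$
Consequently,
$$u\,(\xi\cdot\omega_{m'}^2)\leq0\quad\Longrightarrow\quad\Delta(\mathscr F)\cdot\omega_{m'}\geq u^2(d+18m')\geq18m'.\tag{6.9}$$
Observe that $18m>a+6m$.

For $\mathscr F=\mathscr E_\epsilon$, stability on the general fibre gives $u<0$. By (6.9), $\xi\cdot\omega_m^2<0$. Hence $\mathscr E_\epsilon$ is stable.

Now let $\mathscr F$ be as in the statement. By semistability and (6.9), $u<0$ for every $\mathscr L$. By the existence of relative Harder–Narasimhan filtrations [HL97, Section 2.3], the restriction $\mathscr G$ of $\mathscr F$ to the general fibre is semistable.

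We claim that $\Delta(\mathscr F)\cdot\omega_{m'}\geq0$ for all $m'>0$. If $\mathscr F$ is $\omega_{m'}$–semistable, this is Bogomolov's inequality. Otherwise it follows from (6.9), applied to a destabilising subsheaf. Letting $m'\to0$ gives $\Delta(\mathscr F)\cdot H\geq0$. Therefore
$$4c_2(\mathscr G)-6=\Delta(\mathscr F)\cdot f\leq6+a/m<10;$$
that is, $c_2(\mathscr G)\leq3$.

By Riemann–Roch, $\chi(\mathscr U^+|_\Sigma,\mathscr G)=8-2c_2(\mathscr G)>0$. By Serre duality, there is a non-zero map between these two bundles in one direction or the other. One of them is stable, the other is semistable, and they have the same determinant. Hence this map is an isomorphism.

Thus $\Delta(\mathscr F)\cdot f=6$, and so $\Delta(\mathscr F)\cdot H\leq a$. Proposition 6.7 completes the proof. ∎

### 6.4 Proof of Theorem 1.5

Take $m$ so large that Theorem 6.1 and Proposition 6.8 apply. Conjugation permutes the bundles $\mathbf P(\mathscr E_\epsilon)$ according to its action on $\epsilon$. By Proposition 6.8, the stable bundles with invariants $(2,\ell,\Delta)$ to which $\sigma$ lifts are therefore exactly the $2^{5k/2}$ bundles with $\epsilon$ invariant.

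We show that each of them is definite. By the uniqueness of the HYM connection, the anti-holomorphic lift of $\sigma$ to $\mathbf P(\mathscr E_\epsilon)$ is a fibrewise isometry which preserves the connection. Over a point $y\in X^\sigma$, it acts by conjugation on the sphere of lines through $y$ in a quadric of signature $(4,1)$. Such a quadric contains no real line. Hence the lift is an isometric involution of the sphere without fixed points, that is, the antipodal map. It therefore acts trivially on the Killing fields of the sphere, which form the fibre of the adjoint bundle.

Thus $\mathscr N$ consists of $2^{5k/2}$ points. By (6.5), Theorem 1.4(3) applies and gives $\#\mathscr M_t=1$ for $k=0$ and $\#\mathscr M_t=32$ for $k=2$. None of these instantons is flat, because $\Delta\cdot f=6$. ∎
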